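\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\title[A law of the iterated logarithm]{A Law of the Iterated Logarithm for the Pressure of the Porous Medium Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal modulus of continuity of the pressure $u$ of the porous medium equation, in any dimension $d\geq2$, near every free boundary point outside the initial support at which $u$ has a finite slope $a$. Either $\nabla u$ is bounded near the point, or the upper limit of $|\nabla u|/\log\log(1/u)$ equals $(m-1)a/\pi$. The second case occurs exactly when two fronts collide, unless they meet at one instant along a whole hypersurface. No symmetry and no regularity of the fronts are assumed.
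\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the optimal regularity of solutions to
\begin{equation}\label{main}
\varrho_t=\Delta\varrho^m\quad\text{in }\R^d\times(0,\infty),\qquad \varrho(\cdot,0)=\varrho_0,
\end{equation}
where $m>1$, $d\geq2$, and $\varrho_0\geq0$ is a bounded function with compact support.

The equation describes a gas of density $\varrho$ moving through a porous medium with velocity $-\nabla u$, where $u:=\frac{m}{m-1}\varrho^{m-1}$ is the pressure. The gas spreads at finite speed, so the \emph{wet} set $\Omega:=\{u>0\}$ is separated from the \emph{dry} set $\{u=0\}$ by a \emph{free boundary}. In $\Omega$ the pressure is smooth and solves
\begin{equation}\label{pressure}
u_t=(m-1)u\Delta u+|\nabla u|^2 .
\end{equation}

Let us recall why $\nabla u$ can blow up. By Darcy's law, $|\nabla u|$ is the speed of the free boundary, and there are two familiar ways for this speed to become infinite. One is \emph{focusing}: a round hole accelerates as it closes. The other is a \emph{collision}: two fronts with finite speeds touch, as when two droplets merge. The gap between them then closes like a zipper, and its tips move arbitrarily fast near the point of contact. This suggests that $u$ is not Lipschitz there. It gives no modulus of continuity, since it says nothing about the size of the region where the gradient is large.

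\medskip

In dimension one the pressure is Lipschitz in space, by Aronson \cite{A}. In higher dimensions Caffarelli and Friedman \cite{CF} proved H\"older continuity, and the focusing solutions of Aronson and Graveleau \cite{AG} show that Lipschitz continuity fails in general. Much more is known in situations that exclude both focusing and collisions. For large times, Lipschitz, $C^{1,\alpha}$ and $C^\infty$ regularity were obtained, for suitable data, by Caffarelli, V\'azquez and Wolanski \cite{CVW}, Caffarelli and Wolanski \cite{CW}, and Koch \cite{K}. Short times were treated by Daskalopoulos and Hamilton \cite{DH}. Kienzler, Koch and V\'azquez \cite{KKV} showed that solutions close to a single planar front are smooth. Recently Liu, Wang and Zhou \cite{LWZ} reached the same conclusion for solutions that are monotone in a cone of directions.

As for collisions, Lacey and V\'azquez \cite{LV} studied the local interaction of two identical fronts. Angenent, Aronson, Betel\'u and Lowengrub \cite{AABL} found, by numerics and formal asymptotics, that elongated holes close with their two long sides moving at finite speed. We are not aware of a published result that gives the modulus of continuity of the pressure at a collision when $d\geq2$. We determine it here, together with its constant.

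\subsection{Our results}

Fix a free boundary point $z_0=(x_0,t_0)$ with $x_0\notin\operatorname{supp}\varrho_0$, and set
\[
a:=\limsup_{x\to x_0}\frac{u(x,t_0)}{|x-x_0|},\qquad \Lambda:=\frac{(m-1)a}{\pi}.
\]

\begin{theorem}\label{T.1.1}
Suppose that $a<\infty$. Then either $\nabla u$ is bounded in a neighbourhood of $z_0$, or
\begin{equation}\label{LIL}
\limsup_{\Omega\ni z\to z_0}\frac{|\nabla u(z)|}{\log\log(1/u(z))}=\Lambda>0 .
\end{equation}
\end{theorem}

The two cases can be told apart geometrically. Let $T(x):=\inf\{t>0\,|\,u(x,t)>0\}$ be the arrival time of the gas.

\begin{definition}\label{D.1.2}
We call $z_0$ a \emph{collision point} if there are $a_+,a_->0$ and orthonormal coordinates $x=(x',y)\in\R^{d-1}\times\R$ such that, as $r\to0$,
\[
r^{-1}u(x_0+rx,t_0+rt)\to P(x,t):=a_+(y+a_+t)_++a_-(-y+a_-t)_+
\]
locally uniformly in $\{t\leq0\}$. The collision is \emph{simultaneous} if, for small $\rho>0$, the function $T^*(x'):=\max_{|y-y_0|\leq\rho}T(x',y)$ is constant near $x_0'$.
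\end{definition}

At a collision point $a=\max\{a_+,a_-\}$, so the constant in \eqref{LIL} depends only on the faster front.

\begin{theorem}\label{T.1.3}
Suppose that $a<\infty$. Then \eqref{LIL} holds if and only if $z_0$ is a collision point and the collision is not simultaneous.
\end{theorem}

For example, let $\varrho_0$ be the sum of two Barenblatt profiles with disjoint supports and arbitrary masses. They evolve independently until their supports touch, at a single point. This is a collision, and $T^*(x')>t_0$ for $x'\neq x_0'$ near $x_0'$ by finite propagation. Hence \eqref{LIL} holds there.

\begin{corollary}\label{C.1.4}
If $a<\infty$ and \eqref{LIL} holds, then
\[
\limsup_{x,\bar x\to x_0,\ t\to t_0}\ \frac{|u(x,t)-u(\bar x,t)|}{|x-\bar x|\log\log(1/|x-\bar x|)}=\Lambda .
\]
Moreover $\exp\exp(b|\nabla u|)$ is integrable near $z_0$ for $0<b<1/\Lambda$, and is not for $b>1/\Lambda$.
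\end{corollary}

We make no claim about points with $a=\infty$, such as the focusing points of \cite{AG}.

\medskip

Let us explain, heuristically, where the iterated logarithm comes from. Put $w:=\int_0^t\varrho^m$ and $\zeta:=\nabla w/w_t$. For a planar front, $\zeta$ is the inner normal divided by the speed. In general $\zeta$ is a martingale along a diffusion that runs backward in time with diffusivity $(m-1)u$. Consider a tip that moves with a large speed $1/\theta$. The two fronts keep their different values of $\zeta$, and so appear to form a corner, as long as the diffusion is unlikely to pass from one to the other. To do so within time $s$ it must go around the tip, which by then lies at distance $s/\theta$. Since $u\approx a|y|$ on the faster side, the cheapest route is an arch of a cycloid, and the probability is about $e^{-1/(\Lambda\theta)}$. Each dyadic scale offers one such attempt. Thus the corner is rounded, and $|\nabla u|$ reaches $1/\theta$, at the scale $h$ with $\log(1/h)\approx e^{1/(\Lambda\theta)}$. This is \eqref{LIL}.

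Several ingredients have a history. The function $w$ is the transform of Baiocchi and Duvaut, and the diffusion is a Doob transform. The bound $D^2w\geq-Cw_t$ behind Proposition \ref{P.3.1} has a counterpart for the Stefan problem, due to Figalli, Ros-Oton and Serra \cite[Proposition 3.7]{FRS}. Shrinking the range of $\zeta$ from scale to scale is a quantitative form of the enlargement of monotonicity cones in \cite{CW}. The cycloidal metric is the one that underlies the linear theory in \cite{DH,K}. The barrier in Lemma \ref{L.5.1} uses the Riccati equation familiar from the formulas of Cameron--Martin and L\'evy.

\subsection{Outline of the paper}
Section \ref{s.2} collects standard facts. In Section \ref{s.3} we study $\zeta$ and the backward diffusion. Section \ref{s.4} reduces the problem to collision points and defines the speed of a tip. Sections \ref{s.5} and \ref{s.6} bound the rounding scale from the two sides, and the main results are proved at the end of Section \ref{s.6}. Three elementary lemmas are proved in the appendices.

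\section{Notations and Preliminaries}\label{s.2}

We write $\mu:=m-1$ and $\gamma:=\frac m{m-1}$, so that $\varrho^m=(u/\gamma)^\gamma$. Points are $z=(x,t)$ with $x=(x',y)$, and $x_1$ is the first coordinate of $x$. We set
\[
Q_r(z):=B_r(x)\times(t-r,t+r),\qquad Q_r:=Q_r(0),\qquad u_{z,r}:=r^{-1}u(z+r\,\cdot).
\]
The rescaling $u_{z,r}$ is again the pressure of a solution. Unless stated otherwise, constants $C,c>0$ may depend on $m,d,u$ and $z_0$.

We use the following facts, see \cite{DF,V}. The pressure is bounded, the speed of propagation is finite, and the comparison principle holds. Non-negative solutions that are uniformly bounded in $B_2\times(-2,0]$ are uniformly H\"older continuous in $B_1\times(-1,0]$. By parabolic regularity, locally uniform convergence of solutions is smooth convergence wherever the limit is positive, up to the final time.

The estimate $\Delta u\geq-\frac{d}{(d\mu+2)t}$ of Aronson and B\'enilan \cite{AB} and \eqref{pressure} give
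\begin{equation}\label{2.1}
u_t\geq|\nabla u|^2-u/t\quad\text{in }\Omega .
\end{equation}
Thus $v=tu$ satisfies $v_t\geq|\nabla v|^2/t$. Integrating along a segment parametrized linearly in $\log t$, in the manner of Li and Yau \cite{LY}, we get
\begin{equation}\label{2.2}
u(\bar x,\bar t)\geq\frac t{\bar t}\,u(x,t)-\frac{|x-\bar x|^2}{4(\bar t-t)}\qquad\text{for }0<t<\bar t .
\end{equation}
In particular $\Omega=\{t>T(x)\}$. The next lemma is proved in Appendix \ref{a.A}.

\begin{lemma}\label{L.2.1}
Let $t_1,r,\tau>0$.
\begin{itemize}
\item[(i)] If $B_r(\bar x)$ is dry at time $t_1$ and $u(\bar x,t_1+\tau)>0$, then $u\geq cr^2/\tau$ in $\overline{B_{2r}(\bar x)}\times[t_1+C\tau,2t_1]$. Here $c,C$ depend only on $m,d$.
\item[(ii)] If $u(x,t_1)\leq A(r+|x-\bar x|)$ for all $x$, then $u(x,t)\leq C_A(r+|x-\bar x|+|t-t_1|)$ for $t\geq t_1/2$.
\end{itemize}
\end{lemma}

\section{The Field $\zeta$ and the Backward Diffusion}\label{s.3}

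Choose $R,t_1>0$ such that $B_{3R}(x_0)$ is dry up to time $t_1$. Over this ball the function $w(x,t):=\int_0^t\varrho^m(x,s)\,ds$ satisfies
\[
w_t=\varrho^m,\qquad \Delta w=\varrho,\qquad\{w>0\}=\Omega .
\]
By Schauder estimates and interpolation, $w$ is locally $C^{1,\kappa}$ in $(x,t)$ for some $\kappa\in(0,1)$, and $D^2w=D_x^2w$ is continuous. It is smooth in $\Omega$, and its first derivatives vanish at dry points. In $\Omega$ we define
\[
\zeta=(\zeta',\zeta_d):=\frac{\nabla w}{w_t},\qquad \calL f:=f_t-\mu u\Delta f,\qquad \calM q:=\calL q-2m\nabla u\cdot\nabla q .
\]
Differentiating $w_t=(\Delta w)^m$ gives $\calL w_t=0$ and $\calL\nabla w=0$. Together with \eqref{pressure} this yields
\begin{equation}\label{3.1}
\calL(qw_t)=w_t\calM q,\qquad\calM\zeta=0,\qquad\calM u=-(2m-1)|\nabla u|^2 .
\end{equation}
Statements about $\zeta$, or about other solutions of $\calM q=0$, always refer to wet points. The values of $\zeta$ are unchanged by the rescaling $u_{z,r}$. Taking the time derivative and the divergence of $\nabla w=\zeta\varrho^m$, and using $\nabla\varrho^m=\varrho\nabla u$, we see that
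\begin{equation}\label{3.2}
\text{if $\zeta\equiv\xi$ in an open wet set, then $\nabla u=\xi u_t$ and $u_t=|\xi|^{-2}$ there.}
\end{equation}

\begin{proposition}\label{P.3.1}
There are a cylinder $Q_*$ centred at $z_0$ and $L\geq1$ such that $|\zeta|\leq L$ and $|D^2w|\leq C\varrho$ in $Q_*\cap\Omega$. Moreover, for wet $z\in Q_*$ and dry $\bar z\in Q_*$,
\begin{equation}\label{3.3}
\bar t-t+\zeta(z)\cdot(\bar x-x)\leq C|\bar z-z|^{1+\kappa}.
\end{equation}
\end{proposition}

\begin{proof}
Let $f\leq1$ be continuous on $\overline{B_{2R}(x_0)}\times[t_1,2t_0]$, with $\calL f\leq0$ at wet points and $f\leq0$ at dry points. We first show that
\begin{equation}\label{3.4}
f\leq Cw_t\quad\text{in }B_R(x_0)\times[t_1,2t_0].
\end{equation}
Put $\chi:=(4R^2-|x-x_0|^2)^2$ and $V:=u+\chi$. Since $\mu(\gamma+1)=2m-1$, \eqref{3.1} gives
\[
\frac{V^{\gamma+1}}\gamma\calM V^{-\gamma}=(2m-1)\frac{\chi|\nabla u|^2-u|\nabla\chi|^2}{V}+\Big(2m-(4m-2)\frac uV\Big)\nabla u\cdot\nabla\chi+\mu u\Delta\chi .
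\]
By Young's inequality and $|\nabla\chi|^2\leq C\chi$, the right-hand side is at least $-CV$. So for large $A$ the function $\Psi:=e^{At}(u/V)^\gamma$ satisfies $\calL\Psi>0$ in $\Omega$. Also $\Psi\geq1$ at wet points over $\partial B_{2R}(x_0)$. A positive supremum of $f-\Psi$ would therefore be attained at a wet point with $|x-x_0|<2R$ and $t>t_1$, which is impossible. This proves \eqref{3.4}.

Multiples of $f=\pm\partial_iw$ give $|\zeta|\leq L$. Next, for small $h\in\R^{d+1}$, let
\[
f:=w+h\cdot\nabla_{x,t}w-w(\cdot+h).
\]
With $\tilde\varrho:=\varrho(\cdot+h)$, convexity gives $\calL f=(1-m)\varrho^m+m\varrho^{m-1}\tilde\varrho-\tilde\varrho^m\leq0$. Also $f\leq0$ at dry points and $f\leq C|h|^{1+\kappa}$. Hence $f\leq C|h|^{1+\kappa}w_t$, and $h=\bar z-z$ yields \eqref{3.3}. For spatial $h$ we have $f\leq C|h|^2$, so the same argument gives $D^2w\geq-Cw_t\geq-C\varrho$. As $\Delta w=\varrho$, it follows that $|D^2w|\leq C\varrho$.
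\end{proof}

The derivative of $w$ in the direction $(\xi,-\lambda)$ is $(\zeta\cdot\xi-\lambda)w_t$. Therefore
\begin{equation}\label{3.5}
\text{if $z$ is dry and $\zeta\cdot\xi\leq\lambda$ on the segment from $z$ to $z+(\xi,-\lambda)$, then $z+(\xi,-\lambda)$ is dry.}
\end{equation}
It follows that $T(x_0)=t_0$ and that $T$ is $L$-Lipschitz near $x_0$. Apply Lemma \ref{L.2.1}(i) to $B_r(x)$ at time $T(x)-Lr$, with $\tau=2Lr$ and $r$ a small multiple of $t-T(x)$. After shrinking $Q_*$ we get
\begin{equation}\label{3.6}
u(x,t)\geq c\,(t-T(x))\quad\text{in }Q_* .
\end{equation}

The next lemma converts information on $\zeta$ into information on $\nabla u$.

\begin{lemma}\label{L.3.2}
For each $\eta>0$ there is $\eps>0$ with the following property. Let $z$ be wet, $|z-z_0|\leq\eps$, $\theta>0$, $|e|=1$, and $Q:=B_{\theta u(z)}(x)\times(t-\theta^2u(z),t]$.
\begin{itemize}
\item[(i)] If $|\zeta\cdot e-\theta|\leq\eps\theta$ in $Q$, then $|\nabla u(z)|\leq(1+\eta)/\theta$.
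\item[(ii)] If $|\zeta-\theta e|\leq\eps\theta$ in $Q$, then $\partial_eu(z)\geq(1-\eta)/\theta$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a sequence of such configurations with $\eps\to0$, rotated so that $e$ is fixed. Note that $\theta\leq2L$. Map $Q$ onto $B_1\times(-1,0]$ and divide $u$ by $u(z)$. This preserves the equation and the bound $|D^2w|\leq C\varrho$. It divides $\zeta$ by $\theta$ and multiplies $\nabla u$ by $\theta$.

In the new variables $g:=\partial_ew=(1+O(\eps))\varrho^m$. Hence $|\nabla g|\leq Cg^{1/m}$, so $g^{1/\gamma}$ is uniformly Lipschitz in $x$. Since $u(0)=1$, we get $u\leq C$ in $B_1\times\{0\}$, and then in $B_1\times(-1,0]$ by \eqref{2.2}. Along a subsequence $u$ converges, smoothly near the origin. Passing to the limit in $g_t=\partial_e\varrho^m$ and in \eqref{2.1}, we find $|\nabla u|^2\leq u_t=\partial_eu$ for the limit. So $|\nabla u(0)|\leq1$, which gives (i). In case (ii) we have $\nabla w\to\varrho^me$. Taking the divergence gives $\partial_eu=1$ for the limit near the origin.
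\end{proof}

For a wet point $z\in Q_*$, let $Z_s=(X_s,t-s)$ be given by
\[
dX_s=2m\nabla u(Z_s)\,ds+\sqrt{2\mu u(Z_s)}\,dW_s,\qquad X_0=x,
\]
where $W$ is a standard Brownian motion. We stop $Z$ when it leaves $Q_*$, and refer to \cite{RY} for stochastic calculus. By It\^o's formula the drift of $q(Z_s)$ is $-\calM q$. Since $\calM u^{-\gamma}=0$, the process $u^{-\gamma}(Z_s)$ is a positive local martingale, so its paths are bounded. Thus $Z$ never reaches a dry point. Consequently $q(Z_s)$ is a martingale, up to the exit time from any region in which $q$ is a bounded solution of $\calM q=0$.

\begin{lemma}\label{L.3.3}
Let $h>0$.
\begin{itemize}
\item[(i)] If $\varphi(x,t)$ is affine in $x$, then $\calM(e^\varphi(u+h)^{-\gamma})\geq0$ wherever $\varphi_t\geq\mu(u+h)|\nabla\varphi|^2$.
\item[(ii)] The probability that $X$ moves a distance $r$ within time $\tau$, while $u(Z)\leq h$, is at most $Ce^{-cr^2/(h\tau)}$.
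\item[(iii)] If $Q_{Nh}(z)\subset Q_*$, then $Z$ reaches $\{u\geq h\}$ before leaving $Q_{Nh}(z)$ with probability at least $1-Ce^{-cN}$.
\end{itemize}
\end{lemma}

\begin{proof}
With $V:=u+h$, \eqref{3.1} gives
\[
e^{-\varphi}V^\gamma\calM(e^\varphi V^{-\gamma})=\varphi_t-\mu u|\nabla\varphi|^2-2m\frac hV\nabla u\cdot\nabla\varphi+\gamma(2m-1)\frac h{V^2}|\nabla u|^2 .
\]
The last two terms add up to at least $-\frac{m\mu}{2m-1}h|\nabla\varphi|^2$, which proves (i).

For (ii), take $\varphi=\pm\lambda x_i+2\mu h\lambda^2t$. Optional stopping bounds the probability by $2d\,2^\gamma\exp(-\lambda r/\sqrt d+2\mu h\lambda^2\tau)$. Now optimize in $\lambda$.

For (iii) we may assume that $u(z)<h$ and that $N$ is large. Then $t-T(x)\leq Ch$ by \eqref{3.6}, so $B_{Nh/(2L)}(x)$ is dry at time $t-Nh$. Hence $X$ leaves this ball within time $Nh$, and (ii) applies.
\end{proof}

We also need two facts about the linear equations, proved in Appendices \ref{a.B} and \ref{a.C}. It is important that the first one requires no upper bound on $u$.

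\begin{lemma}\label{L.3.4}
Let $\beta\in(0,1)$ and $|\bar x-x|\leq\ell$. Suppose that $u\geq U>0$, $f\geq0$ and $\calL f=0$ in $\overline{B_{2\ell}(x)}\times[t-\tau,t]$. Then, with $c_\beta>0$ depending only on $\beta$ and $d$,
\[
f(x,t)\geq c_\beta\exp\Big(-\frac{\ell^2}{4\mu U\tau}\Big)\inf_{B_{\beta\ell}(\bar x)\times[t-\tau,t]}f .
\]
\end{lemma}

\begin{lemma}\label{L.3.5}
If $u=P$, then every bounded solution of $\calM q=0$ in $\{P>0,\,t<0\}$ is constant on each of the two components of this set.
\end{lemma}

\section{Blow-ups at Points of Finite Slope}\label{s.4}

\begin{lemma}\label{L.4.1}
Let $z_j=(x_j,t_j)\to z_0$ be free boundary points and $r_j\to0$. Suppose that $u(x,t_j)\leq C(r_j+|x-x_j|)$ for all $x$. Let $w_j,\zeta_j,T_j$ correspond to $u_j:=u_{z_j,r_j}$. Along a subsequence, $u_j\to u_\infty$ and $T_j\to T_\infty$ locally uniformly, $w_j\to w_\infty$ in $C^1_{\rm loc}(\R^{d+1})$, and the following hold.
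\begin{itemize}
\item[(i)] $\{u_\infty>0\}=\{t>T_\infty\}$, and $T_\infty$ is constant on no ball.
\item[(ii)] If $\bar z_j\to\bar z$ and $\zeta_j(\bar z_j)\to\xi$, then $T_\infty(x)\leq\bar t-\xi\cdot(x-\bar x)$ for all $x$.
\item[(iii)] Let $q_j$ be uniformly bounded solutions of the rescaled equations $\calM q=0$ in cylinders that exhaust $\R^{d+1}$. If $q_j\to0$ locally uniformly in $\{u_\infty>0,\,t<0\}$, then $\sup_{Q_1}|q_j|\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
Lemma \ref{L.2.1}(ii) gives $u_j\leq C(1+|z|)$. The convergence follows from the H\"older estimates, the Lipschitz bound on $T$, and the identities $w_j=\int_{T_j}^t\varrho_j^m$ and $\Delta w_j=\varrho_j$. The first part of (i) follows from \eqref{3.6}. If $T_\infty$ were constant on a ball, Lemma \ref{L.2.1}(i) with $\tau\to0$ would make $u_j$ locally unbounded. Part (ii) is the limit of \eqref{3.3}.

For (iii), apply Lemma \ref{L.3.3}(iii) with $N$ large and $Nh$ small. It shows that $q_j\to0$ uniformly on the wet part of every compact subset of $\{t<0\}$. Now start $Z$ in $Q_1$ and stop it when $t=-2$ or $|x|=K$. By Lemma \ref{L.3.3}(ii) the second event has probability at most $Ce^{-cK}$. So $\limsup_j\sup_{Q_1}|q_j|\leq Ce^{-cK}$ for all large $K$.
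\end{proof}

\begin{proposition}\label{P.4.2}
If $a<\infty$, then $\nabla u$ is bounded near $z_0$, or $z_0$ is a collision point.
\end{proposition}

\begin{proof}
Let $\calK$ be the convex hull of the limit values of $\zeta$ at $z_0$. Since $a<\infty$, Lemma \ref{L.4.1} applies with $z_j=z_0$ and any $r_j\to0$. By \eqref{3.3} with $z\to z_0$, and by \eqref{3.5},
\[
T_\infty(x)=-\max_{p\in\calK}p\cdot x .
\]
In particular $\calK\neq\{0\}$. Let $\xi\in\calK\setminus\{0\}$ be the only maximizer of $p\mapsto p\cdot\xi$ on $\calK$. A point of maximal norm has this property. We show that
\begin{equation}\label{4.1}
u_\infty=(t+\xi\cdot x)/|\xi|^2\quad\text{and}\quad\zeta_\infty=\xi\qquad\text{in }H:=\{t<0,\ t+\xi\cdot x>0\}.
\end{equation}

Fix $s>0$ and let $\bar z:=(s\xi,-s|\xi|^2)$. This point lies on the graph of $T_\infty$, and $\nabla T_\infty(s\xi)=-\xi$. By Lemma \ref{L.4.1}(ii), $q_j:=|\xi|^2-\xi\cdot\zeta_j$ tends to $0$ along wet points $\bar z_j\to\bar z$. Also $q_j\geq-o(1)$ on compact sets. By Lemma \ref{L.3.3}(iii) and optional stopping, $q_\infty\geq0$ vanishes at wet points $(x^*,t^*)$ arbitrarily close to $\bar z$. At time $t^*$ the ray $\{\lambda x^*\,|\,\lambda\geq1\}$ is wet, and it enters the wet half-space $H\cap\{t=t^*\}$. By the strong maximum principle $q_\infty=0$, that is $\zeta_\infty=\xi$, on this half-space. The times $t^*$ are dense in $(-\infty,0)$, so $\zeta_\infty=\xi$ in $H$. Now \eqref{4.1} follows from \eqref{3.2} and $u_\infty(\bar z)=0$.

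Take $\xi$ of maximal norm. By \eqref{4.1}, $p\cdot x\leq1$ whenever $p\in\calK$ and $\xi\cdot x=1$. Hence $\calK$ is a segment $[\lambda\xi,\xi]$ with $|\lambda|\leq1$. If $\lambda\geq0$, then $H=\{u_\infty>0,\,t<0\}$. Lemma \ref{L.4.1}(iii) shows that $\zeta(z)\to\xi$ as $z\to z_0$, and Lemma \ref{L.3.2}(i) bounds $\nabla u$. If $\lambda<0$, then \eqref{4.1} also holds for $\lambda\xi$. So for $t\leq0$ the limit $u_\infty$ has the form $P$. It is determined by $\calK$, and hence does not depend on the sequence $r_j$.
\end{proof}

\subsection{Flat scales}
From now on $z_0$ is a collision point. We put $\zeta^\pm:=\pm e_d/a_\pm$. By Lemma \ref{L.2.1}(ii), $u(z)\leq C_1|z-z_0|$ for some $C_1$. For a free boundary point $z=(x,t)$ let
\[
E(z,r):=\sup_{B_1\times(-1,0]}|u_{z,r}-P| .
\]
For $\delta\in(0,1)$, we say that $(z,r)$ is \emph{$\delta$-flat} if
\[
|z-z_0|+r\leq\delta,\qquad E(z,s)\leq\delta\ \text{ for }r\leq s\leq r/\delta,\qquad u(\cdot,t)\leq(2C_1+a+1)|\cdot-x|\ \text{ outside }B_r(x).
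\]
Suppose that $(z_j,r_j)$ is $\delta_j$-flat with $\delta_j\to0$. Then Lemma \ref{L.4.1} applies, with $u_\infty=P$ for $t\leq0$ and $T_\infty(x)=-\max_\pm\zeta^\pm\cdot x$. Moreover
\begin{equation}\label{4.2}
\operatorname{dist}(\zeta_j,[\zeta^-,\zeta^+])\to0\ \text{ in }\R^{d+1},\qquad\zeta_j\to\zeta^\pm\ \text{ in }\{t<0,\ \pm y\geq0\},
\end{equation}
uniformly on the wet parts of compact subsets. Indeed, the first statement follows from Lemma \ref{L.4.1}(ii). So does the second at free boundary points of $P$. At wet points of $P$ it follows from the convergence of $w_j$.

\begin{lemma}\label{L.4.3}
There are $\delta_0,\lambda\in(0,1)$ such that the following hold whenever $(z,r)$ is $\delta_0$-flat.
\begin{itemize}
\item[(i)] If $\calM q=0$ and $|q|\leq1$ in $Q_r(z)$, then $|q-b-b'\zeta_d|\leq\frac12$ in $Q_{\lambda r}(z)$ for some constants with $|b|+|b'|\leq C$.
\item[(ii)] If $\bar z$ is wet, $\bar x'=x'$ and $|\bar z-z|=r$, then $|\nabla u(\bar z)|\leq C$.
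\end{itemize}
\end{lemma}

\begin{proof}
Suppose that (i) fails with $\lambda=1/j$ for $j^{-2}$-flat pairs $(z_j,r_j)$ and functions $q_j$. The pairs $(z_j,r_j/j)$ are $j^{-1}$-flat, and we blow up along them. By interior estimates and Lemma \ref{L.3.5}, a subsequence of $q_j$ converges to constants $c^\pm\in[-1,1]$ on the two components of $\{P>0,\,t<0\}$. Choose $b,b'$ with $b+b'\zeta_d^\pm=c^\pm$. Lemma \ref{L.4.1}(iii), applied to $q_j-b-b'(\zeta_j)_d$, gives a contradiction.

If (ii) fails, blow up along a sequence of counterexamples with $\delta_0\to0$ and $C\to\infty$. The rescaled points $\bar z$ converge to a point $z^*$ on the unit sphere with $(x^*)'=0$. If $u_\infty(z^*)>0$, interior estimates bound the gradients. Otherwise $z^*$ is on the graph of $T_\infty$, so $t^*<0$. Then \eqref{4.2} and Lemma \ref{L.3.2}(i) bound the gradients.
\end{proof}

We may assume that $\delta_0<\min\{a_+,a_-\}/8$. Define $\alpha>0$ by $\lambda^\alpha=\frac12$. The pair $(z_0,r)$ is $\delta_0$-flat for all small $r$. Iterating (i) for the components of $\zeta'$, we find $b,b'\in\R^{d-1}$ with $|\zeta'-b-b'\zeta_d|\leq Cr^\alpha$ in $Q_r(z_0)$. Both $\zeta^+$ and $\zeta^-$ are limit values of $\zeta$ at $z_0$, so $b=b'=0$. Thus
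\begin{equation}\label{4.3}
|\zeta'|\leq Cr^\alpha\quad\text{in }Q_r(z_0).
\end{equation}

\subsection{Tips and their speed}\label{ss.4.2}
We have $T(x_0+x)=t_0-\max_\pm\zeta^\pm\cdot x+o(|x|)$. So for small $\rho$ the maximizers in the definition of $T^*(x')$ tend to $y_0$ as $x'\to x_0'$. We call $(x,T(x))$ a \emph{tip} if $y$ is such a maximizer.

The following setting is used in the rest of the paper. Let $z_j\to z_0$ be tips, and let $R_j\to0$ be positive with $|z_j-z_0|=o(R_j)$. The functions $u_{z_0,R_j}$ are locally equicontinuous in $\R^{d+1}$, so $(z_j,R_j)$ is $o(1)$-flat. Given $\delta\leq\delta_0$, set
\[
r_j:=\inf\{r\in(0,R_j]\ |\ E(z_j,s)\leq\delta\text{ for all }s\in[r,R_j]\}.
\]
Then $r_j=o(R_j)$, and $E(z_j,r_j)=\delta$ if $r_j>0$. For large $j$, the pair $(z_j,r)$ is $\delta$-flat for every positive $r\in[r_j,R_j]$.

Starting from \eqref{4.3}, iterate Lemma \ref{L.4.3}(i) at $z_j$, from scale $R_j$ down to $r_j$, and sum the corrections. This gives $b_j,b_j'=O(R_j^\alpha)$ such that $|\zeta'-b_j-b_j'\zeta_d|\leq Cr^\alpha$ in $Q_r(z_j)$ for all these $r$. In other words, $\zeta$ stays close to a line that is almost parallel to $e_d$.

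Move the origin to $z_j$. Make this line parallel to $e_d$ by a rotation that tends to the identity, and then apply an orthogonal map in $x'$. We obtain $0\leq\theta_j\leq CR_j^\alpha$ such that
\begin{equation}\label{4.4}
|\zeta'-\theta_je_1|\leq Cr^\alpha\quad\text{in }Q_r,\qquad r_j\leq r\leq R_j .
\end{equation}
In these coordinates $E(z_j,\cdot)$ changes by $o(1)$. We think of $1/\theta_j$ as the speed of the tip. By \eqref{3.5},
\begin{equation}\label{4.5}
T(x',0)\geq-(\theta_j+Cr^\alpha)|x'|\qquad\text{for }|x'|\leq r,\quad r_j\leq r\leq R_j .
\end{equation}

\section{Persistence of the Corner}\label{s.5}

We begin with the cost of going around the tip.

\begin{lemma}\label{L.5.1}
For $\eta\in(0,\frac17)$ there are $\delta_1,K,C>0$ with the following property. Suppose that $u\leq ay+\delta_1\rho$ in $(B_{K\rho}\cap\{y\geq0\})\times[-\tau,0]\subset Q_*$. Start $Z$ at a point with $|x|\leq\delta_1\rho$, $y>0$ and $t\leq0$. Then the probability that $Z$ first hits $\{y=0\}$ at a point with $|x'|\geq\rho$ and $t\geq-\tau$ is at most
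\[
C\exp\Big(-\frac{(1-4\eta)\rho}{\Lambda\tau}\Big).
\]
\end{lemma}

\begin{proof}
By scaling let $\rho=1$. By Lemma \ref{L.3.3}(ii) with $h=2aK$, the paths that leave $B_K$ first contribute at most $Ce^{-cK/(a\tau)}$. This is acceptable for large $K$.

For the other paths, take a unit vector $e\in\R^{d-1}$ and put
\[
k:=\frac{1-\eta}{\Lambda\tau},\qquad\psi(t):=k\tan\big(\mu ak(t+\tau/2)\big),\qquad\varphi:=k\,e\cdot x'+\psi(t)\Big(y+\frac{2\delta_1}a\Big).
\]
Since $\mu ak\tau=(1-\eta)\pi$, we have $|\psi|\leq k/\eta$ on $[-\tau,0]$. Also $\psi'=\mu a(k^2+\psi^2)$, so
\[
\varphi_t=\mu(ay+2\delta_1)|\nabla\varphi|^2\geq\mu(u+\delta_1)|\nabla\varphi|^2 .
\]
By Lemma \ref{L.3.3}(i), $e^\varphi(u+\delta_1)^{-\gamma}$ is a supermartingale along $Z$ in our region. If $\delta_1$ is small, its initial value is at most $e^{\eta k}\delta_1^{-\gamma}$. On $\{y=0,\ e\cdot x'\geq1-\eta\}$ it is at least $e^{(1-2\eta)k}(2\delta_1)^{-\gamma}$. So this set is hit with probability at most $2^\gamma e^{-(1-3\eta)k}$. Finitely many such sets cover $\{y=0,\ |x'|\geq1\}$.
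\end{proof}

\begin{proposition}\label{P.5.2}
Let $\eta\in(0,\frac17)$, and let $\delta$ be small depending on $\eta$. In the setting of Section \ref{ss.4.2},
\[
\Lambda\theta_j\log\log(1/r_j)\geq1-7\eta\qquad\text{for all large $j$ with }r_j>0 .
\]
\end{proposition}

\begin{proof}
Suppose that this fails along a subsequence, and blow up along $(z_j,r_j)$ by Lemma \ref{L.4.1}. Let $\bar z$ be a wet point of $u_\infty$ with $\bar t<0$ and $\bar y>0$. We show that $\zeta_\infty(\bar z)=\zeta^+$.

Fix $\eps\in(0,1)$. Start $Z$ at $r_j\bar z$, and stop it when $t=-\eps R_j$, or $|x|=R_j$, or $y=0$. In the first case $\zeta(Z)=\zeta^++o(1)$, by \eqref{4.2} at scale $R_j$. The second case has probability at most $Ce^{-c/\eps}$, by Lemma \ref{L.3.3}(ii).

In the third case $Z$ stops at a wet point $(x',0,t)$ with $|t|\geq r_j|\bar t|$. By \eqref{4.5} with $r=R_j$, the ratio $|x'|/r_j$ tends to infinity uniformly. Let $\rho_k:=(1-\eta)^kR_j$. If $\rho_{k+1}<|x'|\leq\rho_k$, then \eqref{4.5} gives $|t|\leq\rho_k(\theta_j+C\rho_k^\alpha)$. By flatness, Lemma \ref{L.5.1} applies with $\rho=\rho_{k+1}$, provided that $2K\delta\leq\min\{\delta_1,1\}$. So the third case has probability at most
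\[
C\sum_{\rho_k\geq r_j}\exp\Big(-\frac{1-5\eta}{\Lambda(\theta_j+C\rho_k^\alpha)}\Big)\leq C\sum_{k\geq0}e^{-c\rho_k^{-\alpha}}+C\log\frac1{r_j}\,\exp\Big(-\frac{1-6\eta}{\Lambda\theta_j}\Big).
\]
Here we separated the terms with $C\rho_k^\alpha\geq\eta\theta_j$ from the others, and the last term is absent if $\theta_j=0$. The sum on the right tends to $0$ because $R_j\to0$. The last term tends to $0$ by our assumption. Since $\zeta(Z)$ is a bounded martingale and $\eps$ is arbitrary, $\zeta_\infty(\bar z)=\zeta^+$.

Thus in $\{t<0,\,y>0\}$ the function $w_\infty$ depends only on $t+y/a_+$. By \eqref{3.2} and \eqref{4.5},
\[
u_\infty=a_+(y+a_+t-c_+)_+\quad\text{there, for some }c_+\in[0,\infty].
\]
Now $T_\infty$ does not depend on $x'$, by \eqref{4.4}, and $T_\infty\leq0$ because the $z_j$ are tips. If $c_+>0$, then $T_\infty=0$ in $\{0<y<c_+\}$, contrary to Lemma \ref{L.4.1}(i). So $c_+=0$. The same argument applies for $y<0$. Hence $u_\infty=P$ for $t\leq0$, which contradicts $E(z_j,r_j)=\delta$.
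\end{proof}

\section{Rounding of the Corner}\label{s.6}

We now prove the opposite estimate. Below the scale $r_j$ the solution is no longer close to $P$, and the ratio of the speeds of the two fronts is not under control. For this reason we follow only the faster front.

\begin{proposition}\label{P.6.1}
In the setting of Proposition \ref{P.5.2}, suppose that $\theta_j>0$ for all $j$. Then for large $j$ there is a cylinder $Q_h(\bar z)\subset Q_{R_j}$ such that
\[
u\geq h\quad\text{and}\quad\partial_1u\geq\frac{1-\eta}{\theta_j}\quad\text{in }Q_h(\bar z),\qquad\Lambda\theta_j\log\log(1/h)\leq1+3\eta .
\]
\end{proposition}

\begin{proof}
Write $\theta:=\theta_j$ and $r:=e^{-1/\theta}$. Then $r_j\leq r=o(R_j)$, by Proposition \ref{P.5.2} and $\theta\leq CR_j^\alpha$. At scales up to $Cr$, the errors in \eqref{3.3}, relative to $|\bar z-z|$, and in \eqref{4.4} are smaller than every power of $\theta$.

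By flatness $T(0,y)<0$ for $r/2\leq|y|\leq2r$. We move the origin to the free boundary point above a maximizer of $T(0,\cdot)$ on $[-2r,2r]$. Then $T(0,y)\leq0$ for $|y|\leq r$. In $Q_{2r}$ we still have $|\zeta'-\theta e_1|\leq Cr^\alpha$ and $u\leq Cr$. So Lemma \ref{L.3.2}(i) gives
\begin{equation}\label{6.1}
|\nabla u|\leq2/\theta\quad\text{in }Q_r .
\end{equation}
Define the non-decreasing function
\[
\sigma(s):=\min\Big\{\sup_{Q_s}\zeta_d,\ \sup_{Q_s}(-\zeta_d)\Big\}.
\]
By \eqref{4.2}, $\sigma(r)\leq1/a+o(1)$. Fix a small $\eps>0$, depending on $\eta$.

We \textbf{claim} that for large $j$, if $s\leq\theta^6r$ and $\sigma(\theta^{11}s)\geq\eps\theta$, then
\begin{equation}\label{6.2}
\sigma(\theta^{11}s)\leq\sigma(\theta^{-6}s)-\exp\Big(-\frac{1+2\eta}{\Lambda\theta}\Big).
\end{equation}

Assume the claim for now. Then $\sigma(s)<\eps\theta$ for some $s=\theta^{17k}r$ with $k\leq C\exp(\frac{1+2\eta}{\Lambda\theta})$. The number $h:=\theta^2s$ satisfies the last inequality of the proposition. After a reflection in $y$ we have $\zeta_d\leq\eps\theta$ in $Q_s$. Consider
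\[
G:=B_{\eps s}(\tfrac s2e_d)\times(2\eps\theta s,3\eps\theta s).
\]
By \eqref{3.5} and $T(0,y)\leq0$, we have $T\leq\frac32\eps\theta s$ on this ball. So $u\geq c\eps\theta s\geq h$ in $G$, by \eqref{3.6}. Again by \eqref{3.5}, $T(\frac s2e_d-5\eps se_1)\geq4\eps\theta s$. So $u\leq12\eps s/\theta$ in $G$, by \eqref{6.1}.

Hence for $z\in G$ the cylinder $Q$ of Lemma \ref{L.3.2} lies in $Q_s\cap\{|x'|\leq13\eps s,\ y\geq s/4,\ t\leq3\eps\theta s\}$. There \eqref{3.3}, with the origin as the dry point, gives $\zeta_dy\geq-17\eps\theta s$. Therefore $|\zeta-\theta e_1|\leq70\eps\theta$ in $Q$. For small $\eps$, Lemma \ref{L.3.2}(ii) yields $\partial_1u\geq(1-\eta)/\theta$ in $G$. Since $G$ contains a cylinder $Q_h(\bar z)$, the proposition follows.

\medskip

\textbf{Proof of the claim.}
Rescale so that $s=1$. Constants may now depend on $\eps$ and $\eta$. Write $\sigma:=\sigma(\theta^{-6})$, so that $\eps\theta\leq\sigma\leq1/a+o(1)$. We may assume that $\sigma(\theta^{11})>\sigma-\theta^{11}$, since otherwise \eqref{6.2} holds. After a reflection in $y$, we have $\zeta_d\leq\sigma$ in $Q_{\theta^{-6}}$. Put
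\[
f:=(\sigma-\zeta_d)w_t=\sigma w_t-w_y\geq0,\qquad\tilde t:=t+\theta x_1,\qquad D:=\tilde t+\sigma y .
\]

By \eqref{3.5} the point $-\theta^9e_1$ is dry up to time $\theta^{11}$. So $u<1$ in $Q_{\theta^{11}}$ by \eqref{6.1}. By Lemma \ref{L.3.3}(iii) there is a constant $N$ such that $Z$, started in $Q_{\theta^{11}}$, reaches $\{u=1\}$ inside $Q_N$ with probability at least $\frac12$. On $\{u=1\}$ the function $w_t$ is a constant. Since $\sigma-\zeta_d(Z)$ is a non-negative martingale, it suffices to prove that
\begin{equation}\label{6.3}
f(\bar z)\geq\exp\Big(-\frac{1+3\eta/2}{\Lambda\theta}\Big)\qquad\text{for all }\bar z\in Q_N\text{ with }u(\bar z)=1 .
\end{equation}

\smallskip
\emph{Step 1: the free boundary.}
There are points of $Q_{\theta^{11}}$ with $\zeta_d>\sigma-\theta^{11}$, and others with $-\zeta_d>\sigma-\theta^{11}$. Use \eqref{3.3} at these points for an upper bound on $T$, and \eqref{3.5} for a lower bound. For $|x|\leq\theta^{-5}$ we get
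\begin{equation}\label{6.4}
T(x)\leq-\theta x_1-\sigma|y|+\theta^5,\qquad\text{and}\qquad T(x)\geq-\theta x_1-\sigma y-\theta^5\ \text{ if }y\geq0 .
\end{equation}
Also \eqref{3.3}, with the origin as the dry point, gives
\begin{equation}\label{6.5}
\zeta_d\,|y|\leq\tilde t+\theta^5\qquad\text{in }Q_{\theta^{-5}}\cap\{y<0\}.
\end{equation}

\smallskip
\emph{Step 2: two lower bounds on the pressure.}
There is $c_0\in(0,1)$ such that
\begin{equation}\label{6.6}
u\geq c_0D/\sigma^2\qquad\text{in }Q_{\theta^{-3}}\cap\{D\geq\theta^3,\ \sigma y\geq-c_0D\}.
\end{equation}
Indeed, take such a point, and let $\ell:=c_1D/\sigma$ with a small constant $c_1\geq c_0$. The ball $B_\ell(x+2\ell e_d)$ lies in $\{y\geq0\}$. On it $|T-(t-D)|\leq C\sigma\ell$, by \eqref{6.4} and $\theta\leq\sigma/\eps$. If $c_1$ is small, Lemma \ref{L.2.1}(i) with $\tau=3C\sigma\ell$ gives $u(x,t)\geq c\ell/\sigma$. This is \eqref{6.6}.

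Next, if $\sigma\geq c_0/a$, then
\begin{equation}\label{6.7}
u\geq y/\sigma-o(\theta^{-2})\qquad\text{for }|x|\leq4\theta^{-2},\quad y\geq0,\quad|t|\leq2/\theta .
\end{equation}
To see this, rescale by $\theta^{-2}$ and take any sequence with $\theta\to0$ along which $\sigma$ converges. By \eqref{2.2} and $u(0)=0$ we have $u\leq|x|^2/|t|$ for $t<0$. So a subsequence converges locally uniformly in $\{t<0\}$. For the limit, $w$ does not depend on $x'$, $w_y\leq\sigma w_t$, and the wet set in $\{y\geq0\}$ is $\{t+\sigma y>0\}$. In this set $w_y>0$ and $w_{yy}=w_t^{1/m}\geq(w_y/\sigma)^{1/m}$. Integrating in $y$,
\[
u=\gamma w_t^{1/\gamma}\geq\gamma(w_y/\sigma)^{1/\gamma}\geq(t+\sigma y)/\sigma^2 .
\]
Use this at a small negative time, and pass to later times by \eqref{2.2}. This gives \eqref{6.7}.

\smallskip
\emph{Step 3: behind the tip.}
We show that
\begin{equation}\label{6.8}
f\geq\theta^C\qquad\text{in }\Sigma:=Q_{\theta^{-3}}\cap\{y\leq-\theta^3,\ \tilde t\geq0\}.
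\end{equation}
Let $\rho:=\theta^{-4}$ and $x^*:=-2\rho e_1-\frac12\theta^3e_d$. Consider
\[
O:=\{y<-\tfrac12\theta^3,\ \tilde t>0,\ t<\theta^{-3},\ |x-x^*|<4\rho\},\qquad\Phi(x):=\frac{-y-\frac12\theta^3}{4\rho}\Big(\frac{\rho^d}{|x-x^*|^d}-4^{-d}\Big).
\]
Then $O\subset Q_{\theta^{-5}}$. In $O$ we have $x_1>-\rho$, so $\Phi$ is harmonic and at most $1$ there. By \eqref{6.4} and \eqref{3.6}, $u\geq c\theta^4$ in $\overline O$. Where $\tilde t=0$, \eqref{6.5} gives $\zeta_d\leq2\theta^2\leq\sigma/2$, and hence $f\geq\theta^C$. On the rest of the parabolic boundary $\Phi=0$. By the maximum principle $f\geq\theta^C\Phi$ in $\overline O$. Since $\Sigma\subset\overline O$ and $\Phi\geq c\theta^7$ in $\Sigma$, we obtain \eqref{6.8}.

Now let $\bar z$ be as in \eqref{6.3}. Suppose first that $\bar y\leq-\theta^3$. Then $f(\bar z)\geq\theta^C$, by \eqref{6.8} if $\tilde t\geq0$ and by \eqref{6.5} if $\tilde t<0$. This is stronger than \eqref{6.3}. So let $\bar y>-\theta^3$. By \eqref{6.1} the point $\bar x+\theta^3e_d-\frac\theta4e_1$ is wet at time $\bar t$. Then \eqref{6.4} gives $D(\bar z)\geq\theta^2/5$.

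\smallskip
\emph{Step 4: a cycloid from $\bar z$ to $\Sigma$.}
Let $S:=1/\theta$ and $A:=(1+\eta)S^2/(2\pi)$. For $\tau\in[0,S]$ put $\phi:=2\pi\tau/S$ and
\[
Y:=A(1-\cos\phi),\qquad x(\tau):=\bar x+A(\phi-\sin\phi)e_1+\big(Y+k(\tau)/\sigma\big)e_d .
\]
Here $k$ is the piecewise linear function with $k(0)=0$, $k(S/2)=S$ and $k(S)=-c_0\eta S/8$. Write $D(\tau):=D(x(\tau),\bar t-\tau)$. For $\tau\leq S/2$ we have $k=2\tau$. For $\tau\geq S/2$ we have $\theta A(\phi-\sin\phi)\geq(1+\eta)\tau$ and $k\geq-c_0\eta\tau/4$. Therefore
\begin{equation}\label{6.9}
D(\tau)\geq\theta^2/5+\sigma Y+\eta\tau/2,\qquad\sigma y(\tau)\geq-c_0D(\tau)/2 .
\end{equation}
The curve stays in $B_{C\theta^{-2}}$, and $|\dot x|\leq v:=\sqrt{4\pi(1+\eta)Y}+4/\sigma$. Fix a small $\beta>0$. By \eqref{6.9},
\begin{equation}\label{6.10}
\frac{\sigma^2v^2}D\leq4\pi\sigma(1+\beta)(1+\eta)+\frac{C_\beta}D,\qquad\int_0^S\frac{d\tau}D\leq C\log\frac1\theta .
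\end{equation}
By the Cauchy--Schwarz inequality, $J:=\int_0^S\sigma v/D\,d\tau=o(1/\theta)$. Also $J\geq1$, because $|\dot D|\leq C\sigma v$ and $D(S)/D(0)\to\infty$.

Choose $0=\tau_0<\dots<\tau_n=S$ so that the integral of $\sigma v/D$ over each $I_i:=[\tau_i,\tau_{i+1}]$ lies in $[\beta/2,\beta]$. Then $n=o(1/\theta)$. With $D_i:=D(\tau_i)$ and $\ell_i:=\int_{I_i}v$, we have
\[
D=(1+O(\beta))D_i\ \text{ on }I_i,\qquad\beta D_i/3\leq\sigma\ell_i\leq2\beta D_i,\qquad|I_i|\leq\sigma\ell_i .
\]
By \eqref{6.6} and \eqref{6.9},
\[
u\geq(1-C\beta)\,b_iD_i/\sigma^2\qquad\text{in }B_{3\ell_i}(x(\tau_i))\times[\bar t-\tau_{i+1},\bar t]
\]
with $b_i=c_0$. Suppose that $\sigma\geq c_0/a$ and that $I_i$ meets $[\beta S,(1-\beta)S]$. Then $D_i\geq c\beta^2\theta^{-2}$ and $\sigma y(\tau_i)=D_i+O(S)$, so by \eqref{6.7} we may take $b_i=1$.

Let $F_i$ be the infimum of $f$ over $B_{\beta^2D_i/\sigma}(x(\tau_i))\times[\bar t-\tau_i,\bar t]$. At each point of this set we apply Lemma \ref{L.3.4}, with target $x(\tau_{i+1})$, length $(1+3\beta)\ell_i$, time $|I_i|$, and $\beta/8$ in place of $\beta$. Since $\ell_i^2\leq|I_i|\int_{I_i}v^2$, this gives
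\[
F_i\geq c_\beta\exp\Big(-\frac{1+C\beta}{4\mu b_i}\int_{I_i}\frac{\sigma^2v^2}D\,d\tau\Big)F_{i+1}.
\]
If $\sigma<c_0/a$, then $\sigma/b_i\leq1/a$ for all $i$. Otherwise $\sigma/b_i\leq1/a+o(1)$, except on intervals of total length at most $2\beta S$, where $\sigma/b_i\leq C$. In both cases \eqref{6.10} yields
\[
f(\bar z)\geq F_0\geq\exp\Big(-\frac{(1+C\beta)(1+\eta)\pi+o(1)}{\mu a\theta}\Big)F_n ,
\]
with $C$ independent of $\beta$. At the end of the curve $\tilde t=\eta S+O(1)$, $\sigma y=-c_0\eta S/8+O(1)$ and $D_n\leq2\eta S$. So for small $\beta$ the set that defines $F_n$ lies in $\Sigma$, and $F_n\geq\theta^C$ by \eqref{6.8}. Taking $\beta$ small, we obtain \eqref{6.3} and the claim.
\end{proof}

\medskip

\noindent\textbf{Proof of Theorems \ref{T.1.1} and \ref{T.1.3}.}
By Proposition \ref{P.4.2} we may assume that $z_0$ is a collision point. Fix $\eta$ and $\delta$ as in Proposition \ref{P.5.2}.

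Let $\bar z_j\to z_0$ be wet points with $|\nabla u(\bar z_j)|\to\infty$. Choose tips $z_j$ with the same $x'$-coordinate, and choose $R_j\geq|\bar z_j-z_j|$ in Section \ref{ss.4.2}. Lemma \ref{L.4.3}(ii) forces $|\bar z_j-z_j|<r_j$ for large $j$. So $r_j>0$, and $u(\bar z_j)\leq Cr_j$ by Lemma \ref{L.2.1}(ii). By Proposition \ref{P.5.2}, $\theta_j>0$ and $r_j^\alpha=o(\theta_j)$. Hence \eqref{4.4} gives
\begin{equation}\label{6.11}
\zeta\cdot e_1=(1+o(1))\theta_j\quad\text{in }Q_{2r_j}(z_j).
\end{equation}
Lemma \ref{L.3.2}(i) and Proposition \ref{P.5.2} now yield
\[
|\nabla u(\bar z_j)|\leq\frac{1+o(1)}{\theta_j}\leq\frac{\Lambda+o(1)}{1-7\eta}\log\log\frac1{u(\bar z_j)} .
\]
Since $\eta$ is arbitrary, the upper limit in \eqref{LIL} is at most $\Lambda$.

Moreover, \eqref{6.11} and \eqref{3.5} show that $T$ has no local maximum at $x_j$. In a simultaneous collision every tip near $z_0$ is a local maximum of $T$. So in that case there is no such sequence $\bar z_j$, and $\nabla u$ is bounded near $z_0$.

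Finally, suppose that the collision is not simultaneous. Since $T^*$ is Lipschitz, there are points $x_j'\to x_0'$ at which it has a non-zero gradient. Let $z_j$ be tips above them. If $\theta_j=0$ for a large $j$, then $r_j=0$ by Proposition \ref{P.5.2}. Then \eqref{4.5} gives $T^*(x')\geq T^*(x_j')-C|x'-x_j'|^{1+\alpha}$ near $x_j'$, in the original coordinates. This contradicts $\nabla T^*(x_j')\neq0$. So $\theta_j>0$, and Proposition \ref{P.6.1} provides cylinders $Q_h(\bar z)$, converging to $z_0$, and unit vectors $e$ such that
\begin{equation}\label{6.12}
u\geq h\quad\text{and}\quad\partial_eu\geq\frac{1-\eta}{1+3\eta}\,\Lambda\log\log\frac1h\qquad\text{in }Q_h(\bar z).
\end{equation}
Letting $\eta\to0$ proves \eqref{LIL}. \hfill$\Box$

\medskip

\noindent\textbf{Proof of Corollary \ref{C.1.4}.}
By \eqref{LIL}, in small neighbourhoods of $z_0$ and for small $h$, the function $\max\{u,h\}$ is Lipschitz in $x$ with constant $(\Lambda+o(1))\log\log(1/h)$. Taking $h=|x-\bar x|$ bounds the upper limit by $\Lambda$. The reverse inequality follows from \eqref{6.12}, on a segment of length $h$ in the direction $e$.

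If $b\Lambda<1$, then $\exp\exp(b|\nabla u|)\leq u^{-1/2}$ at wet points near $z_0$. This is integrable by \eqref{3.6}. If $b\Lambda>1$ and $\eta$ is small, then by \eqref{6.12} the integral over $Q_h(\bar z)$ is at least $ch^{d+1}\exp((\log\frac1h)^p)$ for some $p>1$. This tends to infinity as $h\to0$. \hfill$\Box$

\appendix

\section{Proof of Lemma \ref{L.2.1}}\label{a.A}

Let $k:=2d\mu+4$. For $\ell,b>0$, the function
\[
V:=\frac{|x-\bar x|^2+\ell^2}{b-k(t-t_1)}
\]
is a positive classical supersolution of \eqref{pressure}, as long as the denominator is positive.

(i) Suppose that $u\leq r^2/(2k\tau)$ in $\overline{B_r(\bar x)}\times[t_1,t_1+\tau]$. Comparing with $V$ for $b=2k\tau$, and letting $\ell\to0$, gives $u(\bar x,t_1+\tau)=0$. So $u>r^2/(2k\tau)$ somewhere in this cylinder. By \eqref{2.2}, for $|x-\bar x|\leq2r$ and $t_1+(18k+1)\tau\leq t\leq2t_1$,
\[
u(x,t)\geq\frac{r^2}{4k\tau}-\frac{9r^2}{72k\tau}=\frac{r^2}{8k\tau}.
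\]

(ii) For $t\leq t_1$ use \eqref{2.2}. For $\ell\geq r$ and $b=\ell/(2A)$ we have $u\leq V$ at time $t_1$, and hence at later times. Given $(x,t)$ with $t>t_1$, choose $\ell=r+|x-\bar x|+4Ak(t-t_1)$. Then $u(x,t)\leq8A\ell$. \hfill$\Box$

\section{Proof of Lemma \ref{L.3.4}}\label{a.B}

Let $d\tilde X_s=\sqrt{2\mu u(\tilde X_s,t-s)}\,dW_s$ with $\tilde X_0=x$. Until $(\tilde X_s,t-s)$ leaves the cylinder, $f(\tilde X_s,t-s)$ is a non-negative martingale. Moreover $\tilde X-x$ is a Brownian motion $\tilde W$ with generator $\Delta$, run with the clock $\int_0^s\mu u\geq\mu Us$.

Let $s_0:=\min\{\mu U\tau,\ell^2\}$. Suppose that $|\tilde W_s-s(\bar x-x)/s_0|<\beta\ell$ for all $s\leq s_0$. Then $\tilde X$ enters $B_{\beta\ell}(\bar x)$ by time $\tau$, before leaving $B_{2\ell}(x)$. By the Cameron--Martin formula, symmetry and Jensen's inequality, this event has probability at least
\[
e^{-\ell^2/(4s_0)}\,\mathbb P\Big(\sup_{s\leq\ell^2}|\tilde W_s|<\beta\ell\Big)\geq c_\beta\,e^{-\ell^2/(4\mu U\tau)} .
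\]
Optional stopping finishes the proof. \hfill$\Box$

\section{Proof of Lemma \ref{L.3.5}}\label{a.C}

Consider the component with $y>0$. Use $y+a_+t$ and $a_+t$ as the new variables $y$ and $t$. The equation becomes
\[
\calM_0q:=q_t-\mu y\Delta q-(2m-1)q_y=0\qquad\text{in }\{y>0,\ t<0\}.
\]
Note that $\calM_0y^{-\gamma}=0$ and $\calM_0y^{-1}=y^{-2}$. Let $g$ be one of $\pm q_t$ and $\pm\partial_iq$ with $i<d$. Then $\calM_0g=0$, and $|g|\leq C/y$ by scaled interior estimates.

Let $\eps>0$. Since $\gamma>1$, we have $g\leq\eps(1+y^{-\gamma})$ outside some slab $0<y_1<y<y_2$. In this slab the equation is uniformly parabolic. So for any $s<t$ the maximum principle gives
\[
g\leq\eps(1+y^{-\gamma})+Ce^{-(t-s)/y_2}/y .
\]
Letting $s\to-\infty$ and then $\eps\to0$, we get $g\leq0$. Hence $q$ depends only on $y$, and so $q=c_1+c_2y^{-\gamma}$. As $q$ is bounded, $c_2=0$. \hfill$\Box$

\end{document}
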